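\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,a4wide}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\Ga}{\Gamma}
\newcommand{\g}{\mathfrak g}
\newcommand{\OO}{\mathcal O}
\newcommand{\eps}{\varepsilon}
\newcommand{\ord}{\operatorname{ord}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}

\title[The generic number of points on curves in a semiabelian variety]
{The generic number of points from a group of finite rank on curves in a semiabelian variety}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a semiabelian variety in characteristic $0$ and $\Ga$ a subgroup of finite rank. We consider curves of bounded degree in $G$ that are not translates of subgroups. For lines in $\Gm^2$, Evertse, Gy\H{o}ry, Stewart and Tijdeman proved that all but finitely many, up to translation by $\Ga$, contain at most two points of $\Ga$. For projective curves over number fields, Caporaso, Harris and Mazur deduced a statement of the same type from the strong Lang conjecture, and asked whether the bound is linear in the genus. We prove unconditionally that, up to translation by $\Ga$, all but finitely many of our curves contain at most $11(2g-2+s)$ points of $\Ga$, where $g$ is the genus and $s$ the number of places at infinity. In particular, on an abelian surface over any number field, only finitely many smooth curves of genus $g\geq2$, up to isomorphism, have more than $22(g-1)$ rational points. We also obtain a bound independent of $\Ga$ for subvarieties of any dimension. Examples show that $11$ cannot be replaced by a number less than $5$.
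\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be an algebraically closed field of characteristic $0$ and let $G$ be a semiabelian variety over $K$, written additively. The rank of a subgroup $\Ga$ of $G(K)$ is the dimension of $\Ga\otimes\Q$. Two closed subsets $X,X'$ of $G$ are called \emph{$\Ga$-equivalent} if $X'=X+\gamma$ for some $\gamma\in\Ga$. By a \emph{coset} we mean a translate of a connected algebraic subgroup. We fix a compactification $\overline G\subset\PP^\nu$ to which the translations of $G$ extend. The degree of a closed subset of $G$ is the sum of the degrees of the closures of its irreducible components. It is invariant under translation.

We begin with curves. Let $C\subset G$ be an irreducible closed curve which is not a coset. Its normalization is a smooth projective curve of genus $g$ with $s$ points removed. We put
\[
\chi(C):=2g-2+s,
\]
and we denote by $n_\Ga(C)$ the number of points of the normalization that lie above $\Ga$. Thus $\#(C\cap\Ga)\leq n_\Ga(C)$. If $\Ga$ has finite rank $r$, then $n_\Ga(C)$ is finite by the Mordell--Lang theorem. Upper bounds exponential in $r$ were given by R\'emond for abelian varieties \cite{R1} and for tori \cite{R2}. By the work of Dimitrov, Gao and Habegger \cite{DGH}, K\"uhne \cite{Ku}, Gao, Ge and K\"uhne \cite{GGK}, and recently Han, Luo and Yu \cite{HLY}, one now has $\#(C\cap\Ga)\leq c^{r+1}$, with $c$ depending only on $\dim G$ and the degree of $C$. A bound valid for all curves must depend on $\Ga$, since $\Ga$ may be generated by any finite set of points of $C$.

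This objection disappears if finitely many $\Ga$-equivalence classes are set aside. In 1988, Evertse, Gy\H{o}ry, Stewart and Tijdeman \cite{EGST} showed that outside finitely many classes, a line $a_1x_1+a_2x_2=1$ in $\Gm^2$ contains at most two points of $\Ga$. (They worked with $S$-units; for general $\Ga$ see \cite[\S1]{Ev}.) Evertse and Gy\H{o}ry \cite{EG} found an analogue for hyperplanes in $\Gm^n$. Evertse \cite{Ev} sharpened it: outside finitely many classes, the points of $\Ga$ on the hyperplane at which no subsum vanishes are covered by $2^n$ proper linear subspaces.

For projective curves, the corresponding statement is the \emph{universal generic bound} of Caporaso, Harris and Mazur \cite{CHM1,CHM2}. It asserts that for each $g\geq2$ there is a number $N(g)$ such that over every number field $F$, only finitely many curves of genus $g$, up to $F$-isomorphism, have more than $N(g)$ rational points. They derived this from the strong Lang conjecture, by an argument that gives no value for $N(g)$. In \cite{CHM2} they asked whether the best such bound, with points counted up to automorphisms of the curve, is $O(g)$. As reported in \cite[\S1.4]{Tu}, Alp\"oge announced in December 2026 proofs of Vojta's conjecture and of the weak form of Lang's conjecture, without releasing them. From the weak form, the argument of \cite{CHM1} gives an unspecified bound depending on $F$. We make no use of this announcement.

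We prove a generic bound, unconditionally and with an explicit linear value, for the curves lying in any given semiabelian variety. We know of no earlier unconditional result of this kind, apart from those for linear equations and for equations that reduce to them.

\begin{theorem}\label{t1}
Let $\Ga$ be a subgroup of $G(K)$ of finite rank and let $d\geq1$. The irreducible curves $C\subset G$ of degree at most $d$ which are not cosets and which satisfy
\[
n_\Ga(C)>11\chi(C)
\]
lie in finitely many $\Ga$-equivalence classes.
\end{theorem}

The bound $11\chi(C)$ involves neither $\Ga$, nor $G$, nor $d$. We state two special cases.

\begin{corollary}\label{c1}
Let $A$ be an abelian variety over a number field $F$, with a projective embedding, and let $g\geq2$, $d\geq1$. Up to $F$-isomorphism, there are only finitely many smooth projective curves $X$ of genus $g$ over $F$ with
\[
\#X(F)>22(g-1)
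\]
which admit an $F$-morphism to $A$ that is birational onto a curve of degree at most $d$. If $\dim A=2$, the same holds for all smooth curves of genus $g$ on $A$ defined over $F$, with no condition on the degree.
\end{corollary}

\begin{corollary}\label{c2}
Let $\Ga$ be a subgroup of $(K^*)^2$ of finite rank and let $d\geq1$. Up to the substitutions $f(X,Y)\mapsto cf(uX,vY)$ with $c\in K^*$, $(u,v)\in\Ga$, only finitely many irreducible polynomials $f\in K[X,Y]$ of total degree at most $d$, with at least three terms, have more than $11d^2$ zeros in $\Ga$.
\end{corollary}

Corollary \ref{c1} establishes the statement of Caporaso, Harris and Mazur, and answers their question, for the curves of bounded degree on a fixed abelian variety. It does not do so for all curves of genus $g$: our method needs $A$ to be fixed.

In higher dimension, the whole dependence of $X\cap\Ga$ on $\Ga$ can likewise be put into a finite list of subvarieties.

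\begin{theorem}\label{t2}
Let $n=\dim G$, let $\Ga$ be a subgroup of $G(K)$ of finite rank and let $d\geq1$. There is a finite set $\mathcal E$ of irreducible closed subvarieties of $G$ with the following property. For every closed subset $X$ of $G$ of degree at most $d$, the set $X\cap\Ga$ is contained in the union of at most
\[
(2^{2n+1}d)^{2^n}
\]
subvarieties of $X$, each of which is $\Ga$-equivalent to a member of $\mathcal E$.
\end{theorem}

Our proofs do not allow one to find the exceptional classes. Their number in Theorem \ref{t1} is at most $c^{r+1}$, where $r$ is the rank of $\Ga$ and $c$ is independent of $\Ga$.

The only arithmetic input is the Mordell--Lang theorem. We apply it to tuples of points on a variable subvariety, as Evertse \cite{Ev} does with Laurent's theorem for hyperplanes; the passage to such tuples is also the basis of \cite{CHM1}. The difficulty lies in the cosets of positive dimension that may arise. For Theorem \ref{t1}, such a coset yields a moving curve, many of whose points travel along straight lines in the Lie algebra of $G$. We count these lines with an analogue of Salmon's flecnode polynomial \cite{Sa}, which is the classical tool for bounding the number of lines on a surface in $\PP^3$ (see \cite{Se}). Salmon's polynomial has degree $11d-24$ for a surface of degree $d$, and our constant $11$ has the same origin. We phrase the argument in terms of derivations, which were used for Mordell--Lang problems by Buium \cite{Bu}. For Theorem \ref{t2} we translate by a point of order $2$ of the subgroup underlying the coset. This extends the specialization at $-1$ in \cite[\S3]{Ev}; a related use of signs occurs in \cite{BS}.

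Section 2 contains the forms of the Mordell--Lang theorem that we need, and Section 3 the count of the lines. Theorem \ref{t1} and its corollaries are proved in Section 4, and Theorem \ref{t2} in Section 5. The examples in Section 6 show that the best constant in Theorem \ref{t1} is at least $5$. We have not determined its exact value.

\section{Subvarieties of semiabelian varieties}

Let $G$ be a semiabelian variety over $K$ and $\Ga$ a subgroup of $G(K)$ of finite rank $r$. The following is the Mordell--Lang theorem, proved by McQuillan \cite{Mc} after work of Laurent, Raynaud, Hindry, Faltings and Vojta. Since $\Ga$ is countable, it follows for any $K$ from the case $K=\mathbb C$.

\begin{proposition}\label{ML}
For every closed subset $W$ of $G$, the set $W\cap\Ga$ is covered by finitely many cosets contained in $W$. In particular, if $W$ is irreducible and $W\cap\Ga$ is Zariski dense in $W$, then $W$ is a coset.
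\end{proposition}

\begin{proposition}\label{constr}
Let $W$ be a constructible subset of $G$ which does not contain a dense open subset of any coset of positive dimension. Then $W\cap\Ga$ is finite.
\end{proposition}

\begin{proof}
We may assume that $W$ is locally closed. Cover $\overline W\cap\Ga$ by finitely many cosets $Z\subset\overline W$, the closure being taken in $G$. If $Z$ meets $W$, then $Z\cap W$ is dense and open in $Z$, and so $Z$ is a point.
\end{proof}

By \cite[Theorem 1.1]{HLY}, the number of cosets in Proposition \ref{ML} may be taken to be at most $c^{r+1}$, with $c$ independent of $\Ga$. Hence a bound of the same shape holds for $\#(W\cap\Ga)$ in Proposition \ref{constr}. This is used only to count the exceptional classes.

\section{Curves over differential fields}

Let $\g$ be the Lie algebra of $G$, and let $\omega$ be the invariant $\g$-valued $1$-form on $G$ which is the identity at the origin. For a field $L\supset K$, a point $P\in G(L)$ and a $K$-derivation $\xi$ of $L$, define the logarithmic derivative
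\[
\ell_\xi(P):=(P^*\omega)(\xi)\in\g\otimes_KL .
\]
It is $L$-linear in $\xi$. Derivations act on $\g\otimes_KL$ through the second factor. Since $\omega$ is closed,
\begin{equation}\label{closed}
\xi\,\ell_\eta(P)=\eta\,\ell_\xi(P)\quad\text{if $\xi$ and $\eta$ commute.}
\end{equation}
The invariant forms span the cotangent space of $G$ at every point. Therefore, if $\ell_\xi(P)=0$, then $\xi$ vanishes on the field $K(P)$ generated by the coordinates of $P$.

For the rest of this section, $k\supset K$ is an algebraically closed field with a $K$-derivation $\partial$. Further, $\overline X$ is a smooth projective curve of genus $g$ over $k$, $S$ is a set of $s$ points of $\overline X$, and
\[
X:=\overline X\setminus S,\qquad \chi:=2g-2+s,\qquad L:=k(X).
\]
We are given a $k$-morphism $f:X\to G_k$, which we also view as a point of $G(L)$, and we assume that
\begin{equation}\label{span}
\text{two of the invariant $1$-forms of $G$ are $k$-linearly independent on $X$.}
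\end{equation}

A \emph{frame} is a pair $(D,\delta)$ of commuting derivations of $L$ such that $D$ extends $\partial$, while $\delta$ is non-zero and vanishes on $k$. Given a frame, the extensions of $\partial$ to $L$ are the derivations $D+p\delta$ with $p\in L$. Any other frame is therefore of the form
\begin{equation}\label{change}
(\tilde D,\tilde\delta)=(D+c\delta,\,h\delta)\quad\text{with } c\in L,\ h\in L^*.
\end{equation}
We denote by $\theta$ the differential of $L/k$ with $\theta(\delta)=1$. Under \eqref{change} it becomes $\tilde\theta=\theta/h$.

For $y\in\overline X(k)$, choose a uniformizer $z$ of the local ring $\OO_y$. Let $D_y$ be the extension of $\partial$ with $D_yz=0$. It acts on expansions in $k((z))$ by applying $\partial$ to each coefficient. Put $\delta_y:=d/dz$ if $y\notin S$ and $\delta_y:=z\,d/dz$ if $y\in S$. Then $(D_y,\delta_y)$ is a frame, and both derivations preserve $\OO_y$. The corresponding $\theta$ generates at $y$ the line bundle $\Omega^1_{\overline X}(S)$, which has degree $\chi$.

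\begin{lemma}\label{reg}
The vectors $\ell_{D_y}(f)$ and $\ell_{\delta_y}(f)$ are regular at $y$. If $y\notin S$, the value of $\ell_{D_y}(f)$ at $y$ is $\ell_\partial(f(y))$.
\end{lemma}

\begin{proof}
For $y\notin S$, write $\omega$ near $f(y)$ as a sum of terms $h\,dh'$ with $h,h'$ regular, and use that $(D_yu)(y)=\partial(u(y))$ for $u\in\OO_y$.

Let $y\in S$. The group $G$ is an extension of an abelian variety $A$ by a torus $\Gm^l$, and the map $X\to A_k$ extends to $y$. Over a Zariski neighbourhood $U\subset A$ of the image of $y$ we have $G|_U\cong U\times\Gm^l$. There, an invariant form is the sum of a regular form on $U$ and a $K$-linear combination of the forms $dt_j/t_j$, where $t_1,\ldots,t_l$ are the coordinates of $\Gm^l$. It remains to note that $D_yu/u$ and $\delta_yu/u$ lie in $\OO_y$ for every $u\in L^*$.
\end{proof}

In particular, the invariant forms pull back to global sections of $\Omega^1_{\overline X}(S)$. So \eqref{span} implies $\chi>0$.

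Given a $K$-linear map $\pi:\g\to K^2$ and a frame, we put
\[
w:=\pi\ell_\delta(f),\qquad b:=\pi\ell_D(f).
\]
These are vectors in $L^2$, and $\delta b=Dw$ by \eqref{closed}. We write $[\,\cdot\,,\cdot\,]$ for the determinant of two vectors.

\begin{lemma}\label{rigid}
Suppose that $\ell_\partial(f(x))=0$ for more than $\chi$ points $x\in X(k)$. Then $\partial$ extends to a derivation of $L$ which vanishes on $K(f)$.
\end{lemma}

\begin{proof}
Under \eqref{change}, the pair $(w,b)$ becomes $(hw,b+cw)$. Hence $[w,b]\,\theta$ does not depend on the frame. By Lemma \ref{reg} it is a global section of $\Omega^1_{\overline X}(S)$ with more than $\chi$ zeros, so it is $0$. This holds for every $\pi$, and $\ell_\delta(f)\neq0$ by \eqref{span}. Therefore $\ell_D(f)=-p\,\ell_\delta(f)$ for some $p\in L$, that is, $\ell_{D+p\delta}(f)=0$.
\end{proof}

We come to the main result of this section. Its hypothesis says that the points $f(x_i)$ move with constant velocities.

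\begin{proposition}\label{flec}
Let $x_1,\ldots,x_N\in X(k)$ be distinct points such that each of the vectors $v_i:=\ell_\partial(f(x_i))$ belongs to $\g$. If $N>11\chi$, then $v_1=\cdots=v_N$.
\end{proposition}

\begin{proof}
Assume that the $v_i$ are not all equal. By \eqref{span}, for a sufficiently general $\pi$ the coordinates $w_1,w_2$ of $w$ are linearly independent over $k$, and the vectors $\pi v_i$ are not all equal. Fix such a $\pi$. Then
\begin{equation}\label{wr}
[w,\delta w]\neq0 .
\end{equation}

\emph{Step 1: a section of $\Omega^1_{\overline X}(S)^{\otimes11}$.} For a frame $(D,\delta)$ and an indeterminate $\lambda$, put
\begin{align*}
W(\lambda)&:=Dw+\lambda\,\delta w,\\
U(\lambda)&:=Db+2\lambda\,Dw+\lambda^2\,\delta w,\\
V(\lambda)&:=D^2b+3\lambda\,D^2w+3\lambda^2\,D\delta w+\lambda^3\,\delta^2w,
\end{align*}
and
\[
Q_2(\lambda):=[w,U(\lambda)],\qquad Q_3(\lambda):=[w,V(\lambda)]+3[W(\lambda),U(\lambda)] .
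\]
By \eqref{wr}, $Q_2$ has degree exactly $2$, while $Q_3$ has degree at most $3$. Let $R\in L$ be their resultant, taken with formal degrees $2$ and $3$.

Let $p\in L$, $\xi:=D+p\delta$ and $a:=\pi\ell_\xi(f)=b+pw$. Using $\delta b=Dw$ one finds
\[
\xi w=W(p),\qquad \xi a=U(p)+(\xi p)w,\qquad \xi^2a=V(p)+3(\xi p)W(p)+(\xi^2p)w .
\]
On forming determinants, the derivatives of $p$ cancel, and we obtain
\begin{equation}\label{intr}
Q_2(p)=[w,\xi a],\qquad Q_3(p)=[w,\xi^2a]+3[\xi w,\xi a].
\end{equation}
Now pass to the frame \eqref{change}. We have $\xi=\tilde D+\tilde p\,\tilde\delta$ with $p=c+h\tilde p$. The vector $a$ is unchanged and $\tilde w=hw$. So \eqref{intr} gives
\[
\tilde Q_2(\tilde p)=hQ_2(p),\qquad \tilde Q_3(\tilde p)=hQ_3(p)+3(Dh+p\,\delta h)Q_2(p).
\]
These hold for all $\tilde p\in L$, hence they are identities of polynomials. The resultant is homogeneous of degree $3$ in $Q_2$ and of degree $2$ in $Q_3$. It does not change when $Q_2$ times a linear polynomial is added to $Q_3$. It is multiplied by $h^6$ under the substitution $\lambda\mapsto c+h\lambda$. Consequently $\tilde R=h^{11}R$, and $R\,\theta^{\otimes11}$ is independent of the frame. Computing it in the frames $(D_y,\delta_y)$ and using Lemma \ref{reg}, we see that it is a global section of $\Omega^1_{\overline X}(S)^{\otimes11}$.

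\emph{Step 2: this section is zero.} Take the frame attached to $y=x_i$. By Lemma \ref{reg} we have $b(x_i)=\pi v_i\in K^2$, so $Db$ and $D^2b$ vanish at $x_i$. Hence so do
\[
Q_2(0)=[w,Db]\quad\text{and}\quad Q_3(0)=[w,D^2b]+3[Dw,Db].
\]
All coefficients of $Q_2,Q_3$ are regular at $x_i$, and it follows that $R(x_i)=0$. Since $N>11\chi$, we conclude that $R=0$.

Fix a frame. The polynomials $Q_2,Q_3$ have a common root $p$ in an extension $L'$ of $L$ of degree at most $2$. Let $\overline X{}'\to\overline X$ be the corresponding cover and $S'$ the inverse image of $S$. The derivations $D,\delta$ extend uniquely to $L'$. Formula \eqref{intr} remains valid in $L'$, and Lemma \ref{reg} applies on $\overline X{}'$. From now on, $\xi=D+p\delta$ and $a=b+pw$ with this $p$. We note that
\begin{equation}\label{da}
\delta a=\xi w+(\delta p)w,\qquad \delta\xi-\xi\delta=(\delta p)\delta .
\end{equation}

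\emph{Step 3: we have $\xi a=0$.} This is the theorem of Monge, Salmon and Cayley that a surface with vanishing flecnode polynomial is ruled; we include the proof. From $Q_2(p)=0$ and \eqref{intr} we get $\xi a=\mu w$ with $\mu\in L'$. Then
\[
0=Q_3(p)=\mu[w,\xi w]+3\mu[\xi w,w]=-2\mu[w,\xi w].
\]
Suppose that $\mu\neq0$. Then $\xi w\in L'w$, and by \eqref{da}, $\delta a=\sigma w$ for some $\sigma\in L'$. Applying the second identity of \eqref{da} to $a$ gives
\[
\delta(\mu w)=\xi(\sigma w)+(\delta p)\sigma w\in L'w .
\]
Thus $\mu[w,\delta w]=0$, which contradicts \eqref{wr}.

\emph{Step 4: we have $a\in k^2$.} For $y\in\overline X{}'(k)$ with uniformizer $z$, write $\xi=D_y+q_y\,z\,d/dz$ with $q_y\in L'$. We claim:
\begin{equation}\label{claim}
\text{if $u\in L'^*$, $\xi u=0$ and $\ord_yu\neq0$, then $q_y\in\OO_y$.}
\end{equation}
Indeed, $q_y\,z\,du/dz=-D_yu$, where $\ord_y(z\,du/dz)=\ord_yu$ and $\ord_y(D_yu)\geq\ord_yu$.

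If a coordinate of $a$ had a pole at $y$, then $q_y\in\OO_y$ by Step 3 and \eqref{claim}. But then
\[
a=\pi\ell_{D_y}(f)+q_y\,\pi\ell_{z\,d/dz}(f)
\]
would be regular at $y$, by Lemma \ref{reg}. So $a$ has no poles. Hence $a\in k^2$, and $\partial a=\xi a=0$.

\emph{Step 5: conclusion.} As $\delta a=0$, formula \eqref{da} shows that $\xi w\in L'w$. So $\xi(w_2/w_1)=0$. The function $w_2/w_1$ is non-constant and does not depend on the frame.

Let $y\in\overline X{}'(k)$ lie above $x_i$, and put $e=(e_1,e_2):=a-\pi v_i\in k^2$. Then $\partial e=0$. By Lemma \ref{reg}, the vector
\begin{equation}\label{vec}
q_y\,z\,\pi\ell_{d/dz}(f)=a-\pi\ell_{D_y}(f)
\end{equation}
is regular at $y$, with value $e$. Suppose that $e\neq0$, say $e_1\neq0$. The vector \eqref{vec} is proportional to $w$, so the non-zero function $u:=w_2/w_1-e_2/e_1$ vanishes at $y$. Since $\xi u=0$, we get $q_y\in\OO_y$ from \eqref{claim}. But $y\notin S'$, so $\ell_{d/dz}(f)$ is regular at $y$, and the left-hand side of \eqref{vec} vanishes at $y$. This contradicts $e\neq0$.

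We have shown that $\pi v_i=a$ for every $i$, contrary to the choice of $\pi$.
\end{proof}

\section{Proof of Theorem 1}

We first arrange the curves in families. By a \emph{family} we mean the following data: an irreducible variety $T$ over $K$; a smooth projective morphism $\overline{\mathcal X}\to T$ whose geometric fibres are connected curves; a closed subscheme $\mathcal S$ of $\overline{\mathcal X}$, \'etale over $T$; and a morphism $f$ from $\mathcal X:=\overline{\mathcal X}\setminus\mathcal S$ to $G$, such that for each $\tau\in T(K)$ the map $f:\mathcal X_\tau\to G$ is the normalization of an irreducible closed curve $C_\tau$.

Every irreducible curve of degree at most $d$ occurs in one of finitely many families. Indeed, these curves are parametrized by a constructible subset of finitely many Chow varieties. In characteristic $0$, the normalization of the curve over the generic point of any irreducible piece is smooth and spreads out over a dense open subset, and one concludes by noetherian induction.

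The curve $C_\tau$ is a coset if and only if the invariant $1$-forms are all proportional on $\mathcal X_\tau$. For if they are proportional, then $C_\tau$ is tangent to a non-zero invariant vector field, so its stabilizer has positive dimension; the converse is clear. The set of $\tau$ for which $C_\tau$ is not a coset is therefore open, and we replace $T$ by this set.

It suffices to prove Theorem \ref{t1} for the curves in one family. The number $\chi=\chi(C_\tau)$ does not depend on $\tau$. Put $N:=11\chi+1$, and let $\mathcal P$ be the variety of tuples $y=(\tau;x_1,\ldots,x_N)$, where $x_1,\ldots,x_N$ are distinct points of $\mathcal X_\tau$. Define
\[
\varphi(y):=\big(f(x_i)-f(x_1)\big)_{i=1,\ldots,N}\in G^N,\qquad C_y:=C_\tau-f(x_1).
\]
Neither $\mathcal P$ nor $\varphi$ depends on $\Ga$.

\begin{lemma}\label{coset}
Let $Y$ be an irreducible locally closed subvariety of $\mathcal P$ such that the closure $Z$ of $\varphi(Y)$ is a coset. Then $Z$ is a point, and the curve $C_y$ is the same for all $y\in Y(K)$.
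\end{lemma}

\begin{proof}
Let $k$ be an algebraic closure of $K(Y)$. The generic point of $Y$ gives a curve $X=\overline X\setminus S$ over $k$, distinct points $x_1,\ldots,x_N\in X(k)$, and a morphism $f:X\to G_k$. We subtract $f(x_1)$ from $f$, so that $f(x_1)=0$. Condition \eqref{span} holds, because it is an open condition on $Y$ which is satisfied at the closed points. The point $(f(x_1),\ldots,f(x_N))$ is a generic point of $Z$, and this embeds $K(Z)$ in $k$.

Let $Z$ be a translate of the connected subgroup $B$ of $G^N$. The first coordinate is zero on $Z$, hence on $B$. Suppose that $B\neq0$, and choose a non-zero vector $(v_1,\ldots,v_N)\in\g^N$ in the Lie algebra of $B$. Then $v_1=0$. The corresponding invariant vector field is tangent to $Z$. So it defines a $K$-derivation of $K(Z)$, which we extend to a derivation $\partial$ of $k$. By construction, $\ell_\partial(f(x_i))=v_i$ for all $i$. Proposition \ref{flec} gives $v_i=v_1=0$ for all $i$, a contradiction. Hence $Z$ is a point.

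Thus $f(x_i)\in G(K)$, and $\ell_\partial(f(x_i))=0$ for all $i$ and every $K$-derivation $\partial$ of $k$. Let $m:=\dim Y$, and let $\partial_1,\ldots,\partial_m$ be the partial derivatives with respect to a transcendence basis of $k/K$. By Lemma \ref{rigid}, they extend to derivations of $L=k(X)$ which vanish on $K(f)$. These extensions are linearly independent over $L$, so $L$ has transcendence degree at least $m$ over $K(f)$. As $L$ has transcendence degree $m+1$ over $K$, the field $K(f)$ has transcendence degree at most $1$ over $K$.

This means that the morphism $\mathcal X\times_TY\to G$ given by $(x,y)\mapsto f(x)-f(x_1)$ sends the generic point into an irreducible closed curve $C_0$ defined over $K$. Its source is irreducible, so its whole image lies in $C_0$. Therefore $C_y=C_0$ for all $y\in Y(K)$.
\end{proof}

Suppose that the constructible set $\varphi(\mathcal P)$ contained a dense open subset $U$ of a coset of positive dimension. Then some irreducible component of $\varphi^{-1}(U)$ would dominate this coset, contrary to Lemma \ref{coset}. So by Proposition \ref{constr}, the set $\varphi(\mathcal P)\cap\Ga^N$ is finite. By Lemma \ref{coset} again, $C_y$ is constant on each irreducible component of each fibre of $\varphi$. Hence there are only finitely many curves $C_y$ with $\varphi(y)\in\Ga^N$.

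Now let $n_\Ga(C_\tau)>11\chi$. Choose distinct points $x_1,\ldots,x_N$ of $\mathcal X_\tau$ above $\Ga$. They define a point $y\in\mathcal P$ with $\varphi(y)\in\Ga^N$, and $C_\tau=C_y+f(x_1)$ is $\Ga$-equivalent to $C_y$. This proves Theorem \ref{t1}. \qed

\medskip
The number of irreducible components of a fibre of $\varphi$ is bounded. So the remark at the end of Section 2 shows that there are at most $c^{r+1}$ exceptional classes, with $c$ independent of $\Ga$.

\begin{proof}[Proof of Corollary \ref{c1}]
Apply Theorem \ref{t1} with $K=\overline F$ and $\Ga=A(F)$, which is finitely generated. If $X$ is as in the statement and $C$ is its image, then $n_\Ga(C)\geq\#X(F)>11\chi(C)$. So these images lie in finitely many $\Ga$-equivalence classes. Translation by a point of $\Ga$ is defined over $F$, so equivalent images have $F$-isomorphic normalizations.

Now let $\dim A=2$. A smooth curve $X\subset A$ of genus $g\geq2$ has self-intersection number $2g-2>0$. It is therefore ample, and it defines a polarization of $A$ over $F$ of degree $(g-1)^2$. The polarizations of a given degree form finitely many orbits under $\operatorname{Aut}_F(A)$ \cite[Theorem 18.1]{Mi}. After applying an $F$-automorphism of $A$, the degree of $X$ is thus bounded in terms of $A$ and $g$, and the first part applies.
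\end{proof}

\begin{proof}[Proof of Corollary \ref{c2}]
Take $G=\Gm^2\subset\PP^2$. The cosets of dimension $1$ are defined by binomials, so the curve $C$ defined by $f$ is not a coset. We have $2g-2\leq d^2-3d$ and $s\leq3d$, whence $\chi(C)\leq d^2$.
\end{proof}

\section{Proof of Theorem 2}

We use two standard facts on degrees. The first is B\'ezout's inequality $\deg(X\cap X')\leq\deg X\cdot\deg X'$. The second is that a closed set of degree at most $M$ which does not contain a given irreducible variety $X$ lies in a hypersurface of $\PP^\nu$ of degree $M$ which does not contain $X$.

Put $\kappa:=2\cdot4^n$. Call an irreducible closed subvariety $X$ of $G$ of degree $e$ \emph{exceptional} if $X\cap\Ga$ is not contained in any proper closed subset of $X$ of degree at most $\kappa e^2$. This property depends only on the $\Ga$-equivalence class of $X$. A point is exceptional if and only if it belongs to $\Ga$.

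\begin{proposition}\label{exc}
For every $e\geq1$, the exceptional subvarieties of degree $e$ lie in finitely many $\Ga$-equivalence classes.
\end{proposition}

\begin{proof}
Put $M:=4^ne$ and $N:=1+\binom{M+\nu}{\nu}$. Let $X$ be exceptional of degree $e$, with stabilizer $H$. The group $(G/H)[2]$ has at most $4^n$ elements. For each of its non-zero elements $\eps$, the translate $X+\eps$ is well defined and different from $X$. Let $X^\circ$ be the set of points of $X$ which lie on none of these translates. Then $X\setminus X^\circ$ is a proper closed subset of $X$ of degree at most $Me$. In particular $X^\circ\cap\Ga$ is not empty, and on replacing $X$ by a $\Ga$-equivalent variety we may assume that $0\in X^\circ$.

Since $2Me=\kappa e^2$, every form of degree $M$ that vanishes on $X^\circ\cap\Ga$ vanishes on $X$. By linear algebra, we can choose $x_1,\ldots,x_N\in\Ga$, not necessarily distinct, such that
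\begin{enumerate}
\item[(a)] $x_1=0$ and $x_1,\ldots,x_N\in X^\circ$;
\item[(b)] every form of degree $M$ that vanishes at $x_1,\ldots,x_N$ vanishes on $X$.
\end{enumerate}

Suppose that there are infinitely many pairwise inequivalent such $X$. We may assume that they have the same dimension. View the tuples $(X;x_1,\ldots,x_N)$ just chosen as points in the product of a Chow variety with $G^N$. Let $Y$ be an irreducible component of positive dimension of their Zariski closure. The chosen tuples are dense in $Y$. Hence a constructible condition that holds for all of them holds on a dense open subset of $Y$. After shrinking $Y$, every point $y\in Y$ therefore consists of an irreducible variety $X_y\subset G$ of degree $e$ and $N$ points of $X_y$.

An algebraic subgroup of $G$ over any extension of $K$ is the closure of its torsion points, so it is defined over $K$. We apply this to the stabilizer of the generic $X_y$. Shrinking $Y$ further, we may assume that all $X_y$ have the same stabilizer $H$, and then that (a) and (b) hold at every point of $Y$. The variety $X_y$ is not constant on $Y$, since $Y$ still contains infinitely many of the chosen tuples.

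Let $\psi:Y\to(G/H)^N$ send a tuple to the images of $x_1,\ldots,x_N$. By Proposition \ref{ML}, the closure $Z$ of $\psi(Y)$ is a translate of a connected subgroup $B$. By (a), the first coordinate is zero on $B$.

First assume that $B=0$. Then for any $y,y'\in Y$, the variety $X_{y'}$ contains the $N$ points belonging to $y$. By (b) it contains $X_y$, and so it equals $X_y$. This is a contradiction.

Now assume that $B\neq0$. Then $B$ has a point $\beta=(\beta_1,\ldots,\beta_N)$ of order $2$, and $\beta_1=0$. The set $\psi(Y)$ contains a dense open subset $U$ of $Z$, and $U$ meets $U-\beta$. So there are $y=(X;x_1,\ldots,x_N)$ and $y'$ in $Y$ with $\psi(y')=\psi(y)+\beta$. Writing $X':=X_{y'}$, we obtain
\begin{equation}\label{shift}
x_i\in X'+\beta_i\quad(i=1,\ldots,N).
\end{equation}
The union of the varieties $X'+\eps$ with $\eps\in(G/H)[2]$ has degree at most $M$ and contains all the $x_i$. By (b) it contains $X$. Hence $X'=X+\eps_0$ for some $\eps_0\in(G/H)[2]$. Then \eqref{shift} reads $x_i\in X+\eps_0+\beta_i$, and (a) forces $\beta_i=\eps_0$ for all $i$. Since $\beta_1=0$, we get $\beta=0$. This is again a contradiction.
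\end{proof}

Let $\mathcal E$ be a set of representatives for the classes of exceptional subvarieties of degree at most $(\kappa d)^{2^n}$. It is finite by Proposition \ref{exc}.

Let $X$ be closed of degree at most $d$. We start with the list of its irreducible components, and repeat the following operation. The exceptional members of the list are kept. Each other member $V$ is replaced by the irreducible components of a proper closed subset of $V$, possibly empty, which contains $V\cap\Ga$ and has degree at most $\kappa(\deg V)^2$.

At every stage the members of the list lie in $X$ and cover $X\cap\Ga$. If the sum of their degrees is $\Delta$ before the operation, it is at most $\kappa\Delta^2$ afterwards. After $n$ operations this sum is at most $(\kappa d)^{2^n}$, and every member which is not exceptional is a point outside $\Ga$. Discarding these points, we obtain Theorem \ref{t2}. \qed

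\section{Curves with many points}

We give two examples with $n_\Ga(C)\geq5\chi(C)$ for infinitely many classes of curves $C$. The first lies in a torus and the second in an abelian surface.

Let $\rho$ be a primitive cube root of unity, and let $\Ga=\Ga_1^2$, where $\Ga_1\subset K^*$ is generated by $2$, $-1$ and $\rho$. For $z=2,4,8,\ldots$ put $t:=z+z^{-1}$, and consider the curve
\begin{equation}\label{bil}
xy-1=t(x-y)
\end{equation}
in $\Gm^2$. It has genus $0$ and four places at infinity, so $\chi=2$. It is invariant under $(x,y)\mapsto(1/x,1/y)$ and $(x,y)\mapsto(-y,-x)$, which generate a group of order $4$. It contains the points
\[
(1,1),\qquad(z^3,z),\qquad(\rho z,-\rho^2z),
\]
whose orbits have $2$, $4$ and $4$ elements. (The last two come from the duplication formula for the sine; compare \cite{My}.) This gives $10=5\chi$ points of $\Ga$. For a curve $\alpha xy+\beta x+\gamma y+\delta=0$, the quantity $\beta\gamma/(\alpha\delta)$ is invariant under translation. For \eqref{bil} it equals $t^2$, so our curves are pairwise inequivalent.

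Replacing $x,y$ by $x^m,y^m$, and $\Ga$ by its inverse image, we get infinitely many classes of irreducible curves of degree $2m$ with at least $10m^2$ points. So the order of magnitude $d^2$ in Corollary \ref{c2} is correct.

For Corollary \ref{c1} we use a known family of curves of genus $3$ with $16$ automorphisms (see \cite{HS}), together with \'etale covers of its members.

\begin{proposition}
For every odd $g\geq3$ there are a number field $F$, an abelian surface $A$ over $F$, and infinitely many pairwise non-isomorphic curves of genus $g$ over $F$, which map birationally over $F$ onto curves of bounded degree in $A$ and have at least $10(g-1)$ rational points.
\end{proposition}

\begin{proof}
Let $E$ be the elliptic curve $y^2=x^3-x$. Choose a number field $F_0$ containing $\sqrt{-1}$ such that $E(F_0)$ is infinite. For $t\in F_0\setminus\{0,\pm1\}$, let $X_t$ be the normalization of the curve $x(P)x(Q)=t$ in $E\times E$. Its function field is given by
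\[
y_1^2=x^3-x,\qquad y_2^2=(t/x)^3-t/x .
\]
This is a biquadratic cover of the $x$-line, branched at the six points $0,\infty,\pm1,\pm t$. So $X_t$ has genus $3$. The function $\eta:=xy_1y_2$ satisfies
\begin{equation}\label{eta}
\eta^2=t(x^2-1)(t^2-x^2).
\end{equation}
Hence the four points of $X_t$ above $x=0$ and $x=\infty$ are $F_0$-rational if $-t$ is a square in $F_0$.

Now let $P,Q\in2E(F_0)$ be points of infinite order with $x(P)\neq\pm x(Q)$, and take $t:=x(P)x(Q)$. In this way we obtain infinitely many values of $t$, and we discard $\pm1$. By the duplication formula $x(P)$ and $x(Q)$ are squares, so $-t$ is a square. Let $\iota$ be the automorphism $(x,y)\mapsto(-x,\sqrt{-1}\,y)$ of $E$. The points
\[
(\pm P,\pm Q),\quad(\pm Q,\pm P),\quad(\pm\iota P,\pm\iota Q),\quad(\pm\iota Q,\pm\iota P),
\]
with independent signs, lie above non-branch values of $x$. They give $16$ further $F_0$-rational points of $X_t$. Thus $\#X_t(F_0)\geq20$.

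Write $g=2m+1$, and choose an isogeny $\phi:E'\to E$ of degree $m$ over $\overline{\Q}$. Since $E(F_0)$ is finitely generated, there is a number field $F\supset F_0$ over which $E'$, $\phi$ and all points of $\phi^{-1}(E(F_0))$ are defined. Let $X_t'$ be the pull-back of $\phi$ along the first projection $X_t\to E$. This projection is ramified and has degree $2$, so it does not factor through an isogeny of degree greater than $1$. Hence $X_t'$ is a geometrically connected \'etale cover of $X_t$ of degree $m$. It has genus $g$ and at least $20m=10(g-1)$ points over $F$. It maps birationally onto a curve in $A:=E'\times E$ whose degree does not depend on $t$.

Finally, $X_t$ is a double cover of the genus one curve \eqref{eta}, whose $j$-invariant is a non-constant function of $t$. By de Franchis' theorem, a given curve covers only finitely many curves of genus $3$, and each of these has only finitely many involutions. So the curves $X_t'$ fall into infinitely many isomorphism classes, even over $\overline{\Q}$.
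\end{proof}

\end{document}
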